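\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\gH}{\mathfrak H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eH}{e_{\rm H}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\1}{\mathds 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
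\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} (#2).}
\allowdisplaybreaks

\title[Decay of metastable condensates]{Tunneling decay of metastable condensates in the mean-field dynamics of interacting bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ bosons in 3D with an attractive mean-field interaction and a shallow trap, at couplings slightly below the binding threshold. The gas starts in a non-degenerate local minimizer of the Hartree energy, dressed with its Bogoliubov vacuum. Hartree and Bogoliubov theory predict that this state is stationary. We prove that under the unitary many-body evolution it decays exponentially, up to an error which vanishes as $N\to\infty$ uniformly in time. The rate is $\exp(-2NS+o(N))$, where $2S$ is the action of a bounce solution of the Hartree equation in imaginary time. This establishes, for this system, the instanton formula of Coleman and of Levit, Negele and Paltiel, and it determines when the mean-field description breaks down.
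\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N$ bosons move in $\R^3$ according to the mean-field Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N h_{x_j}+\frac1{N-1}\sum_{1\le j<k\le N}w(x_j-x_k),\qquad h=-\Delta+V,
\end{equation}
on $\gH^N=\bigotimes_{\rm sym}^NL^2(\R^3)$. The interaction is attractive and has the form
\begin{equation}\label{eq:w}
w=-\lambda\, g*g,\qquad \lambda>0,
\end{equation}
where $g\not\equiv0$ is an even, non-negative Schwartz function. A negative Gaussian is the simplest example. The trap $V$ is a Schwartz function with
\begin{equation}\label{eq:V}
V\le0,\qquad V\not\equiv0,\qquad \sup_x\,\la x\ra^4\big(|V(x)|+|x\cdot\nabla V(x)|\big)<\varepsilon,
\end{equation}
where $\la x\ra=(1+|x|^2)^{1/2}$ and $\varepsilon$ is a small constant. Such a trap does not bind a single particle. None of $g,\lambda,V$ depends on $N$.

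Our question is how long Hartree and Bogoliubov theory describe the evolution $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$ of a stable condensate, and what happens afterwards.

\subsection{Metastable condensates}

The energy per particle of $u^{\otimes N}$ is the Hartree functional
$$
\cE(u)=\la u,hu\ra-\frac\lambda2\,q(|u|^2),\qquad q(\rho):=\|g*\rho\|_{L^2}^2 .
$$
If $u$ is spread over a large length $\ell$, its kinetic energy is of order $\ell^{-2}$, while its interaction energy is of order $\ell^{-3}$. Dense and dilute states are therefore separated by an energy barrier. For $\lambda$ slightly below the value at which $\cE$ starts to take negative values, there is a dense \emph{local} minimizer $u_0$ with positive energy. Its chemical potential is negative, so removing a few particles costs energy. Energy is gained only if a macroscopic part of the gas crosses the barrier, and the Hartree equation does not allow this.

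\subsection{Time evolution}

\subsubsection*{Norm approximation}
The description of $\Psi_N(t)$ in norm, by a Hartree state with quasi-free fluctuations, goes back to Hepp \cite{Hepp} and Ginibre and Velo \cite{GV} in Fock space, and to Lewin, Nam and Schlein \cite{LNS} in $\gH^N$. Nam and Napi\'orkowski \cite{NN}, building on ideas of Grillakis and Machedon \cite{GM}, obtained it for the potentials $N^{3\beta}w(N^\beta x)$ with $\beta<1/3$. It was extended to $\beta<1$ in \cite{BNNS} and to $\beta=1$ in \cite{COS}.

Less is known about the time of validity. General Gr\"onwall bounds reach at best times of order $\log N$. For dispersing condensates, the bound of \cite{NN} reaches a power of $N$, and Nam, Rademacher and Soffer \cite{NRS} recently proved a bound which is uniform in time for $\beta=0$. For a stationary condensate on the torus, Benedikter, Boccato and Morellini \cite{BBM} obtained an error which grows linearly in time. All these results are upper bounds on the error.

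\subsubsection*{Tunneling}
In physics, a metastable state is expected to decay like $e^{-\Gamma t}$, where $-\log\Gamma$ is to leading order the action of a solution of the classical equations in imaginary time, called the bounce. This rule was formulated by Coleman \cite{Coleman} for the false vacuum and by Levit, Negele and Paltiel \cite{LNP} for mean-field theories. It has been applied to the collapse of attractive condensates \cite{Stoof,UL,FA}, and to the explosion of self-bound states of many bosons \cite{LNPop,SSY}, which is the situation considered here.

For semiclassical Schr\"odinger operators in a fixed dimension, the corresponding statement on shape resonances is due to Helffer and Sj\"ostrand \cite{HS}; see also \cite{FLM,DM}. These methods do not apply to \eqref{eq:HN}, where the dimension grows with $N$ and the limiting phase space is infinite-dimensional. We are not aware of an earlier proof of the rule for the dynamics of a Bose gas.

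In the present paper we prove both the exponential law and the formula for the exponent. The difficult part is the \emph{lower} bound on $\Gamma$. The rate is a spectral density evaluated at a single energy, so one has to exclude cancellations in an exponentially small oscillatory quantity. We do this by constructing a quasimode whose error is, up to a negligible term, a \emph{positive} mixture of Hartree states $u^{\otimes N}$ with $u\ge0$ on the outer edge of the barrier. We then show that such states cannot interfere destructively in real time.

The construction starts from a stochastic Hubbard--Stratonovich representation, which is known in physics \cite{CCD,JCLG}, and uses the Freidlin--Wentzell approach to exit problems \cite{FW}. The passage from a quasimode to an exponential law by means of Mourre theory follows the idea of Orth \cite{Orth}.

\section{Main result}\label{sec:main}

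We first state the ingredients of the proof and then the theorem. We write $\|\cdot\|$ for $L^2$-norms and $\dG(b)=\sum_jb_j$ for a one-body operator $b$. Constants $c,C>0$ do not depend on $N$, and $N$ is always large.

\subsection{The Hartree state and its fluctuations}

For normalized $u$, let
$$
h_u=h+w*|u|^2,\qquad \mu_u=\la u,h_uu\ra,\qquad \zeta_u=(h_u-\mu_u)u .
$$
Given a small $\kappa>0$, the lowest energy of a dense state is
\begin{equation}\label{eq:eH}
\eH=\inf\big\{\cE(u):\ \|u\|=1,\ q(|u|^2)\ge\kappa\big\}.
\end{equation}
A minimizer $u_0\ge0$, with $\mu:=\mu_{u_0}$, is called \emph{non-degenerate} if
\begin{equation}\label{eq:nondeg}
h_{u_0}-\mu+2K\ge c>0\quad\text{on }\{u_0\}^\perp,\qquad K(x,y)=u_0(x)w(x-y)u_0(y).
\end{equation}

\begin{lemma}[Metastable Hartree states]\label{lem:Hartree}
Let $\varepsilon,\kappa$ and then $e_*>0$ be sufficiently small, depending only on $g$. The couplings $\lambda$ for which $0<\eH<e_*$ form a non-empty open interval, and for these $\lambda$ the following statements hold.
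\begin{itemize}
\item[(i)] If $\|u\|=1$ and $q(|u|^2)\le4\kappa$, then $\cE(u)\ge\frac12\|\nabla u\|^2$. If moreover $q(|u|^2)\ge\kappa$, then $\cE(u)\ge3e_*$.
\item[(ii)] Non-negative minimizing sequences for \eqref{eq:eH} are precompact in $H^1$. Every minimizer $u_0\ge0$ is a positive Schwartz function with $q(u_0^2)>4\kappa$, $h_{u_0}u_0=\mu u_0$ and $\mu<0$.
\item[(iii)] Let $u_0\ge0$ be a minimizer and replace $(V,\lambda)$ by $(V-s\,g*g*u_0^2,\lambda-s)$. For small $s>0$, the conditions \eqref{eq:V} and $0<\eH<e_*$ still hold, and $u_0$ is the only non-negative minimizer and is non-degenerate.
\end{itemize}
\end{lemma}

From now on we make the following assumption. By (iii), it holds for a dense set of the pairs $(V,\lambda)$ considered in the lemma.

\medskip\noindent{\bf Assumption (A).} \emph{We have \eqref{eq:w}, \eqref{eq:V} and $0<\eH<e_*$, with $\varepsilon,\kappa,e_*$ sufficiently small depending only on $g$. The non-negative minimizer $u_0$ of \eqref{eq:eH} is unique and non-degenerate.}
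\medskip

Let $Q=1-|u_0\ra\la u_0|$ and $\cN_+=\dG(Q)$. The unitary map $U_N$ of \cite{LNSS} sends $\sum_{n=0}^Nu_0^{\otimes(N-n)}\otimes_s\psi_n$ to $(\psi_n)_{n=0}^N$ in the Fock space over $\{u_0\}^\perp$. On this Fock space, the Bogoliubov Hamiltonian is
$$
\bH=\dG\big(Q(h_{u_0}-\mu+K)Q\big)+\frac12\iint(QKQ)(x,y)\,(a_x^*a_y^*+a_xa_y)\dd x\dd y .
$$
Since $K\le0$, condition \eqref{eq:nondeg} makes the full Hessian of $\cE$ positive. We use the following standard consequences \cite[Appendix A]{LNSS}. We have $\bH\ge c\,\cN_+-C$, and the lowest eigenvalue $E_{\rm B}$ of $\bH$ is simple and isolated. The ground state is
$$\Omega_{\rm B}=c_0\exp\Big(\frac12\iint k(x,y)a_x^*a_y^*\dd x\dd y\Big)\Omega,\qquad c_0>0,$$
where $\Omega$ is the vacuum and $k$ is a Hilbert--Schmidt kernel, which is real because $\bH$ is real. All moments of $\cN_+$ in $\Omega_{\rm B}$ are finite. We set
$$
\Theta_N=U_N^*\1(\cN_+\le N)\Omega_{\rm B},\qquad E_N=N\eH+E_{\rm B}.
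$$
The state $\Theta_N$ has the form of the initial data in \cite{LNS,NN}. Its Hartree--Bogoliubov evolution is a multiplication by a phase.

To distinguish dense from dilute configurations, we use the function $q_N=q(N^{-1}\sum_j\delta_{x_j})$ on $\R^{3N}$. Let $\chi,\widetilde\chi\ge0$ be fixed smooth functions of $q_N$ with $\chi^2+\widetilde\chi^2=1$, such that $\chi=0$ for $q_N\le2\kappa$ and $\chi=1$ for $q_N\ge3\kappa$.

\begin{proposition}[Gap inside the barrier]\label{prop:gap}
We have $\|(H_N-E_N)\Theta_N\|\to0$ and $\|\widetilde\chi\Theta_N\|\to0$. Moreover, uniformly for $\Psi\in D(H_N)$ with $\|\Psi\|\le1$,
\begin{equation}\label{eq:gap}
c\|\chi\Psi\|^2\le\big\|\big(H_N-E_N+|\Theta_N\ra\la\Theta_N|\big)\Psi\big\|+o(1).
\end{equation}
\end{proposition}

\subsection{The bounce}

Among the normalized non-negative functions in $H^1(\R^3)$, let
$$
\cD=\{u:\cE(u)\ge\eH\},\qquad \cS=\{u: q(u^2)\le\kappa,\ \cE(u)\le\eH\},\qquad \partial\cS=\cD\cap\cS .
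$$
Thus $\cS$ is the allowed region outside the barrier. A \emph{controlled path} is a non-zero solution $\varphi_t\ge0$, continuous in $H^1$, of
\begin{equation}\label{eq:control}
\partial_t\varphi_t=-h\varphi_t+\sqrt\lambda\,(g*\xi_t)\varphi_t,\qquad \xi\in L^2_{\rm loc}\big(\R;L^2(\R^3,\R)\big).
\end{equation}
We write $u_t=\varphi_t/\|\varphi_t\|$ for the normalized path; the symbol $u_0$ always denotes the minimizer. The action of the path on $[t_0,t_1]$ is
\begin{equation}\label{eq:J}
J=\int_{t_0}^{t_1}\Big(\frac12\|\xi_t\|^2-\eH\Big)\dd t-\log\frac{\|\varphi_{t_1}\|}{\|\varphi_{t_0}\|}.
\end{equation}
We define
\begin{equation}\label{eq:S}
S=\inf\big\{J:\ \varphi_{t_0}=u_0,\ t_1<\infty\text{ is the first time at which }u_t\in\cS\big\}.
\end{equation}

\begin{proposition}[Bounce]\label{prop:bounce}
We have $0<S<\infty$. There is a solution $\varphi_t\ge0$, $t\in\R$, of the Hartree equation in imaginary time
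\begin{equation}\label{eq:bounce}
\partial_t\varphi_t=-(h+w*\rho_t)\varphi_t,\qquad \rho_t=\varphi_t\varphi_{-t},
\end{equation}
with $\varphi_0\in\partial\cS$ and $\varphi_t/\|\varphi_t\|\to u_0$ as $t\to-\infty$, such that
$$
2S=\lim_{T\to\infty}\bigg\{\int_{-T}^T\!\Big(\la\varphi_{-t},(\partial_t+h)\varphi_t\ra+\frac12\la\rho_t,w*\rho_t\ra-\eH\Big)\dd t+2\log\|\varphi_{-T}\|\bigg\}.
$$
\end{proposition}

Equation \eqref{eq:bounce} is the instanton equation of \cite{LNP,FA}, and the last expression is its Euclidean action with the boundary term.

\subsection{Mixtures of Hartree states}

We use the Hilbert norm and the compact subsets of $H^1$ given by
$$
\|u\|_\Sigma^2=\|(1-\Delta)^{10}u\|^2+\|\la x\ra^{20}u\|^2,\qquad B_M=\{u\ge0:\|u\|=1,\ \|u\|_\Sigma\le M\}.
$$
Let $A_1=-i(x\cdot\nabla+\frac32)$ and $A=\dG(A_1)$ be the generators of dilations. The first key ingredient is the following quasimode.

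\begin{proposition}[Positive quasimode]\label{prop:quasi}
There is $M<\infty$ such that, for large $N$, there exist $E\in\R$, a unit vector $\psi\in D(H_N)$, a positive measure $\pi$ on $B_M$ of mass at most $C$, and a positive measure $\nu$ on $B_M\cap\partial\cS$ of mass
$$m=e^{-NS+o(N)}$$
with the following properties, where $r:=(E-H_N)\psi$.
\begin{itemize}
\item[(i)] $\|\psi-\Theta_N\|\to0$ and $E-E_N\to0$.
\item[(ii)] $\big\|\psi-\int u^{\otimes N}\dd\pi(u)\big\|+\big\|r-\int u^{\otimes N}\dd\nu(u)\big\|\le e^{-N}m$.
\item[(iii)] $\|A\psi\|\le C\sqrt N$, $\|\la A/N\ra^3\psi\|\le C$ and $\|\la A/N\ra^2r\|\le Cm$.
\end{itemize}
\end{proposition}

The second key ingredient says that the states in this mixture do not return, and that they add up constructively before they leave.

\begin{proposition}[Overlaps in real time]\label{prop:overlap}
Fix $M$. For $u\in B_M\cap\partial\cS$ and $v\in B_M$, let $d=\|u-v\|$ and
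$$F_{v,u}(s)=\big\la v^{\otimes N},e^{-is(H_N-N\eH)}u^{\otimes N}\big\ra .$$
Then the following statements hold uniformly in $u,v,s$.
\begin{itemize}
\item[(i)] $|F_{v,u}(s)|\le C\exp\big(-cN\min\{1,d^2+s^2\}\big)$ for all $s\ge0$.
\item[(ii)] If also $v\in\partial\cS$ and $d,|s|\le N^{-2/5}$, then $|F_{v,u}(s)|\ge c\,e^{-CN(d^2+s^2)}$ and $\arg F_{v,u}(s)\to0$ as $N\to\infty$.
\end{itemize}
\end{proposition}

\subsection{Main result}

Let $\gamma_\Psi$ be the one-body density matrix of $\Psi\in\gH^N$, with $\Tr\gamma_\Psi=N\|\Psi\|^2$.

\begin{theorem}[Decay of a metastable condensate]\label{thm:main}
Under Assumption (A), there exist $E_N^*\in\R$ and $\Gamma_N>0$ with
\begin{equation}\label{eq:main-rate}
\lim_{N\to\infty}\frac1N\log\Gamma_N=-2S
\end{equation}
such that the following holds. Let $\Psi_N(0)\in\gH^N$ satisfy $\|\Psi_N(0)-\Theta_N\|\to0$, and let $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$. Then
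\begin{equation}\label{eq:main-norm}
\lim_{N\to\infty}\ \sup_{t\ge0}\ \big\|\chi\Psi_N(t)-e^{-itE_N^*-t\Gamma_N/2}\,\Theta_N\big\|=0,
\end{equation}
and for every compact operator $b$ on $L^2(\R^3)$,
\begin{equation}\label{eq:main-dm}
\lim_{N\to\infty}\ \sup_{t\ge0}\ \Big|\frac1N\Tr\big(b\,\gamma_{\Psi_N(t)}\big)-e^{-t\Gamma_N}\la u_0,bu_0\ra\Big|=0 .
\end{equation}
\end{theorem}

The proof is given in Section \ref{sec:proof}.

\begin{remark}
By \eqref{eq:main-norm}, the error in Bogoliubov's norm approximation is
$$\min_{\vartheta\in\R}\|\Psi_N(t)-e^{i\vartheta}\Theta_N\|^2=2\big(1-e^{-t\Gamma_N/2}\big)+o(1)$$
uniformly in $t\ge0$. So, up to a phase, the approximation holds at times $t_N$ \emph{if and only if} $t_N\Gamma_N\to0$. By \eqref{eq:main-dm}, the same condition is necessary and sufficient for complete condensation on $u_0$.
\end{remark}

\begin{remark}
The condensate does not evaporate gradually. At every time the state is a superposition of the intact initial state, with probability $e^{-t\Gamma_N}$, and of a state with only $o(N)$ particles in any bounded region.
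\end{remark}

\begin{remark}
The form \eqref{eq:w} makes the stochastic representation real, and is essential for our method. The smallness of $\varepsilon$ and $e_*$ provides the barrier and ensures that the gas disperses once it is outside. We do not treat $N$-dependent potentials, and we do not determine the prefactor of $\Gamma_N$.
\end{remark}

\section{The Hartree functional}\label{sec:Hartree}

\subsection{Proof of Lemma \ref{lem:Hartree}}

For normalized $u$, the inequalities of Young and Gagliardo--Nirenberg give
\begin{equation}\label{eq:GN}
q(|u|^2)\le C\min\{1,\|\nabla u\|^3\},
\end{equation}
and Hardy's inequality gives $h\ge-\frac34\Delta$. Fix a normalized $f\in H^1$ and take $\kappa\le q(|f|^2)$. Then $\eH\le0$ for $\lambda\ge\lambda_2:=2\|\nabla f\|^2/q(|f|^2)$. If $\lambda\le\lambda_2$ and $q(|u|^2)\le4\kappa$, then $q(|u|^2)\le C\kappa^{1/3}\|\nabla u\|^2$, and hence
$$\cE(u)\ge\tfrac12\|\nabla u\|^2\ge c\,q(|u|^2)^{2/3}.$$
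This proves (i). By \eqref{eq:GN}, the same bound holds for all normalized $u$ if $\lambda$ is below some $\lambda_1(g)>0$. Since $\eH$ is continuous and strictly decreasing in $\lambda$, the condition $0<\eH<e_*$ defines a non-empty open subinterval of $(\lambda_1,\lambda_2)$. There $\cE\ge0$ on the whole unit sphere. We take $e_*\le\min\{1,\lambda_1\kappa/4\}$.

To prove (ii), note that for $0<\|z\|^2=p\le1$,
$$\cE(z)=p\,\cE\big(z/\sqrt p\big)+\frac\lambda2\,\frac{1-p}{p}\,q(|z|^2).$$
Thus $\cE(z)\ge0$, and $\cE(z)\ge\eH+(1-p)\lambda\kappa/4$ if $q(|z|^2)\ge\kappa$. Let $u_n\ge0$ be a minimizing sequence. By (i), $q(u_n^2)>4\kappa$ for large $n$, so $\|u_n\|_{L^4}\ge c$. By the non-vanishing lemma \cite{Lions}, a subsequence satisfies $u_n(\cdot+y_n)\rightharpoonup v\ne0$ for some $y_n\in\R^3$. In the decomposition $u_n=v(\cdot-y_n)+z_n$, the mass, $q$ and $\cE$ are additive up to $o(1)$. One of the two pieces has $q\ge\kappa$, and by the above bounds its mass tends to $1$. Since $v\ne0$, we get $\|v\|=1$. It follows that $z_n\to0$ in $L^2$ and $\cE(z_n)\to0$, so $z_n\to0$ in $H^1$. If $|y_n|\to\infty$, then $v$ has energy $\eH$ without the trap, and a suitable translate has smaller energy with the trap. This is impossible, which proves compactness.

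The constraint on $q$ is inactive, so $h_{u_0}u_0=\mu u_0$ with $\mu=\eH-\frac\lambda2q(u_0^2)<0$. Hence $u_0$ is smooth, positive and exponentially decaying together with its derivatives. Moreover, $\mu$ is the lowest eigenvalue of $h_{u_0}$, and it is simple and isolated.

The replacement in (iii) adds $\frac s2q(|u|^2-u_0^2)-\frac s2q(u_0^2)$ to $\cE(u)$. It also adds $2s\,q(u_0v)$ to the quadratic form of $h_{u_0}-\mu+2K$ at a real $v\perp u_0$. Before the replacement, this form is non-negative, with essential spectrum in $[-\mu,\infty)$. Since $\widehat g(0)\ne0$, analyticity of the Fourier transform shows that $q(\rho)>0$ for every exponentially decaying $\rho\ne0$. This gives uniqueness and non-degeneracy. \qed

\subsection{Coercivity}

In the rest of the paper we replace $g$ by $\sqrt\lambda\,g$ and $\kappa$ by $\lambda\kappa$, so that $\lambda=1$. This does not affect the smallness conditions, since $\lambda_1<\lambda<\lambda_2$. By Lemma \ref{lem:Hartree}(i) and \eqref{eq:GN}, a normalized $u$ with $q(|u|^2)\le\kappa$ and $\cE(u)\le2\eH$ satisfies
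\begin{equation}\label{eq:outer}
\|\nabla u\|^2\le4\eH,\qquad q(|u|^2)\le C\eH^{3/2}\le\min\{\eH,\kappa/2\}.
\end{equation}
For $u\in\cD\cap H^2$ we set $\cG(u)=\cE(u)-\eH+\|\zeta_u\|^2$.

\begin{lemma}\label{lem:coercive}
Let $u\in\cD\cap H^2$.
\begin{itemize}
\item[(i)] If $q(u^2)\le\kappa$ and $\cE(u)\le2\eH$, then $\|\zeta_u\|\ge c$.
\item[(ii)] We have $\|u-u_0\|_{H^1}^2\le C\cG(u)$. If $u$ is close to $u_0$ in $H^1$, then also $\cE(u)-\eH\le C\|\zeta_u\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:outer}, $\mu_u=\cE(u)-\frac12q(u^2)\ge\eH/2$. Since $u\ge0$ and $V,w\le0$,
$$-\Delta u\ge\tfrac12\eH u+\zeta_u .$$
Let $\omega_R$ be the probability density proportional to $\la x/R\ra^{-5}$. Choose $R\ge1$ such that $-\Delta\omega_R\le\frac14\eH\omega_R$. Convolving with $\omega_R$, we get $0\le\frac14\eH\,\omega_R*u\le-\omega_R*\zeta_u$, so $\|\zeta_u\|\ge\frac14\eH\|\omega_R*u\|$. Finally, $\omega_R\ge R^{-3}\omega_1$ and $\|\omega_1*u\|\ge1-C\|\nabla u\|\ge\frac12$.

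(ii) Near $u_0$, Taylor's formula and \eqref{eq:nondeg} show that both $\cE(u)-\eH$ and $\la\zeta_u,u-u_0\ra$ are comparable to $\|u-u_0\|_{H^1}^2$. This gives both claims there. Away from $u_0$ we have $\cG\ge c$ by (i) and Lemma \ref{lem:Hartree}(ii), and $\|u\|_{H^1}^2\le C(1+\cG(u))$.
\end{proof}

\subsection{Controlled paths}

For a controlled path, let $\eta_t=\xi_t-g*u_t^2$. Differentiating $\log\|\varphi_t\|$ and completing the square, we find
\begin{equation}\label{eq:J2}
J=\int_{t_0}^{t_1}\Big(\frac12\|\eta_t\|^2+\cE(u_t)-\eH\Big)\dd t .
\end{equation}
The integrand is non-negative while $u_t\in\cD$. A path starting at $u_0$ stays in $\cD$ until it reaches $\cS$. By parabolic regularity, $u_t\in H^2$ for almost every $t$, and
\begin{equation}\label{eq:dE}
\frac{\mathrm d}{\mathrm dt}\cE(u_t)=-2\|\zeta_{u_t}\|^2+2\la\zeta_{u_t},(g*\eta_t)u_t\ra\le-\|\zeta_{u_t}\|^2+C\|\eta_t\|^2 .
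\end{equation}
We call the path with $\eta=0$ the gradient flow. If $q(u^2)\le\kappa$ and $\cE(u)=\eH+\delta$ with $\delta\ge0$ small, then by Lemma \ref{lem:coercive}(i) the gradient flow from $u$ reaches $\cS$ with action $O(\delta^2)$. Immediately afterwards, its energy is strictly below $\eH$.

We also note that on a bounded time interval, the map
\begin{equation}\label{eq:cont}
(\varphi_{t_0},\xi)\mapsto\varphi\in C([t_0,t_1];H^1)
\end{equation}
is continuous for the $H^1$-topology in $\varphi_{t_0}$ and the weak topology on bounded sets in $\xi$. Indeed, if $\xi^n\rightharpoonup\xi$, then by Gr\"onwall's inequality it suffices to show that $\int_{t_0}^te^{-(t-s)h}(g*(\xi^n_s-\xi_s))\varphi_s\dd s\to0$ in $H^1$, uniformly in $t$. This holds because $\xi\mapsto(g*\xi)\varphi_s$ is a Hilbert--Schmidt operator from $L^2$ to $H^1$ which depends continuously on $s$.

\begin{lemma}\label{lem:paths}
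Let $\varphi$ be a controlled path with $u_t\in\cD$ on $[t_0,t_1]$, $\|\varphi_{t_0}\|=1$ and $\cE(u_{t_0})+J\le L$. The following bounds hold with $C_L$ independent of $t_0,t_1$.
\begin{itemize}
\item[(i)] $\int_{t_0}^{t_1}(\cG(u_t)+\|\eta_t\|^2)\dd t\le C_L$.
\item[(ii)] If $\varphi'$ solves \eqref{eq:control} with the same $\xi$, then $\|\varphi'_t-\varphi_t\|\le C_L\|\varphi'_{t_0}-\varphi_{t_0}\|\,\|\varphi_t\|$ on $[t_0,t_1]$. For $t\ge t_0+1$, this holds with the $H^1$-norm on the left.
\item[(iii)] If $u_{t_1}\in\cS$ and $t_1\ge t_0+1$, then $J\ge S-C_L\|u_{t_0}-u_0\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:J2} and \eqref{eq:dE}. The logarithmic derivative of $\|\varphi_t'-\varphi_t\|/\|\varphi_t\|$ is at most
$$\la u_t,(h-g*\xi_t)u_t\ra-\inf\operatorname{spec}(h-g*\xi_t).$$
We claim that this is at most $C(\cG(u_t)+\|\eta_t\|^2)$. If $\cG(u_t)+\|\eta_t\|^2=\delta^2$ is small, then $h-g*\xi_t$ differs from $h_{u_0}$ by a potential of size $O(\delta)$. So its ground state is within $O(\delta)$ of $u_0$, and hence of $u_t$, in $H^1$, which gives the claim. Otherwise the claim follows from the crude bound $C(1+\|u_t\|_{H^1}^2+\|\eta_t\|)$. Now (i) gives the $L^2$-bound in (ii). Also by (i), the propagator from $t-1$ to $t$ maps $L^2$ to $H^1$ with norm at most $C_L$, and $\|\varphi_{t-1}\|\le C_L\|\varphi_t\|$. This gives the $H^1$-bound.

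In (iii) we may assume that $\delta=\|u_{t_0}-u_0\|$ is small, since $J\ge0$ and $S$ is finite (see below). Take $\varphi'_{t_0}=u_0$. By (ii) and \eqref{eq:J}, the actions of $\varphi$ and $\varphi'$ on any interval $[t_0,t]$ differ by $O(\delta)$. If $\varphi'$ reaches $\cS$ by time $t_1$, then $S\le J+O(\delta)$. If not, then by (ii) and \eqref{eq:outer} it satisfies $q\le\kappa$ and $\cE\le\eH+O(\delta)$ at time $t_1$, and we complete it by the gradient flow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounce}]
A path from $u_0$ to $\cS$ passes through energies at least $3e_*$, so $S>0$ by \eqref{eq:J2} and \eqref{eq:dE}. For $\xi=0$, we have $\|e^{-th}u_0\|\ge\|e^{t\Delta}u_0\|\ge c\la t\ra^{-3/4}$ since $V\le0$. Hence $\liminf_{t\to\infty}\la u_t,hu_t\ra=0$, so this path reaches $\cS$ and $S<\infty$.

Take a minimizing sequence $\varphi^n$, shifted and normalized so that it ends at time $0$ with $\|\varphi^n_0\|=1$. Extend it to $(-\infty,0]$ by letting it rest at $u_0$ with $\eta=0$. For every $R$, Lemma \ref{lem:paths}(i) gives $t_n\in[-2R,-R]$ with $\|u^n_{t_n}-u_0\|^2\le C/R$. By Lemma \ref{lem:paths}(ii), on $[-T,0]$ with $T\le R-1$, the path $\varphi^n$ is within $C_TR^{-1/2}$ of a multiple of the path which starts from $u_0$ at $t_n$. For fixed $R$ the latter paths form a precompact set, by \eqref{eq:cont}. Thus a subsequence of $\varphi^n$ converges in $H^1$, locally uniformly in time.

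The limit is a controlled path in $\cD$ on $(-\infty,0]$ which ends in $\cS$ and has action at most $S$. Since $\int(\cG+\|\eta\|^2)\dd t<\infty$, Lemma \ref{lem:coercive} and \eqref{eq:dE} give $u_t\to u_0$ as $t\to-\infty$. We stop the path when it first reaches $\cS$, and shift and normalize as before. By Lemma \ref{lem:paths}(iii), its action equals $S$.

Now replace $\xi$ by $\xi+s\xi'$, with $\xi'$ compactly supported in time, and let $J(s)$ be the action on $(-\infty,0]$. The path changes by $O(s)$ in $H^1$. If it first reaches $\cS$ at a time $t_s\le0$, then $t_s\to0$, and its action on $[t_s,0]$ is at least $-C|s\,t_s|$. Otherwise it can be completed with action $O(s^2)$. In both cases $J(s)\ge S-o(s)$, so $J'(0)=0$. By \eqref{eq:J} and Duhamel's formula,
$$J'(0)=\int_{-\infty}^0\la\xi_t',\xi_t-g*(\varphi_t\widetilde\varphi_t)\ra\dd t,\qquad\text{where }\ \partial_t\widetilde\varphi_t=(h-g*\xi_t)\widetilde\varphi_t,\ \ \widetilde\varphi_0=\varphi_0 .$$
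Thus $\xi_t=g*(\varphi_t\widetilde\varphi_t)$. Setting $\varphi_t=\widetilde\varphi_{-t}$ for $t>0$ gives \eqref{eq:bounce}. The integrand in the formula for $2S$ equals $\frac12\|\xi_{-|t|}\|^2-\eH$, so this formula follows from \eqref{eq:J}.
\end{proof}

\section{The Hamiltonian on the two sides of the barrier}\label{sec:static}

Since $|\nabla q_N|^2\le C/N$, localization with $\chi$ and $\widetilde\chi$ produces IMS errors of size $O(N^{-1})$. We write $\cT=\dG(-\Delta)$, and $\varrho$ for the empirical measure of $x_1,\dots,x_N$.

\begin{proof}[Proof of Proposition \ref{prop:gap}]
\step1{Bogoliubov's approximation} On the subspace $\cN_+\le N$ we have
\begin{equation}\label{eq:Bog}
U_N(H_N-N\eH)U_N^*=\bH+R_N,\qquad R_N^2\le CN^{-1}(\cN_++1)^3 .
\end{equation}
This is \cite[Proposition 3]{NN} with $\beta=0$ for a stationary condensate. The remainder there does not involve the one-body operator, and its estimate uses only $w\in L^1\cap L^\infty$ and $u_0\in L^\infty$. It follows that $\|(H_N-E_N)\Theta_N\|\to0$.

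Next, $q(\varrho-u_0^2)=N^{-2}\sum_{j,k}y(x_j,x_k)$ with a bounded kernel $y$ satisfying $\int y(x,x')u_0(x)^2\dd x=0$. So its expectation in a state with $\|\Psi\|\le1$ is at most $C\|Q_1\Psi\|+C/N$. Since $q(u_0^2)>4\kappa$, this gives
\begin{equation}\label{eq:conc}
\|\widetilde\chi\Psi\|^2\le CN^{-1/2}\|\cN_+^{1/2}\Psi\|+CN^{-1}.
\end{equation}
In particular, $\|\widetilde\chi\Theta_N\|\to0$.

\step2{Leading order} Let $G\ge0$ be smooth, with $G=1$ on $[0,\kappa]$ and $G=0$ on $[2\kappa,\infty)$. We claim that for every $\delta>0$ there is $c_\delta>0$ such that
\begin{equation}\label{eq:leading}
H_N+NG(q_N)^2\ge N\eH+c_\delta(\cN_+-\delta N)-o(N).
\end{equation}
For a one-body density matrix $\gamma$ with trace $1$ and density $\rho$, the corresponding inequality is
\begin{equation}\label{eq:leading1}
\Tr(h\gamma)-\tfrac12q(\rho)+G(q(\rho))^2\ge\eH+c_\delta\big(\Tr(Q\gamma)-\delta\big).
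\end{equation}
The left side is at least $\eH$, because $\Tr(h\gamma)\ge\la\sqrt\rho,h\sqrt\rho\ra$, $\cE\ge0$ and $\eH<1$. If it tends to $\eH$ along a sequence, then $\sqrt\rho\to u_0$ in $H^1$. Hence $\Tr(h_{u_0}\gamma)\to\mu$ and $\Tr(Q\gamma)\to0$. This proves \eqref{eq:leading1}.

To deduce \eqref{eq:leading}, we condition on a few particles, as in \cite{BH}. Let $(x_1,\dots,x_N)$ have law $|\Psi|^2$. Put $Y=(x_1,\dots,x_n)$ with $n=\lfloor\sqrt N\rfloor$, and let $\gamma_Y$ be the conditional density matrix of the last particle, with density $\rho_Y$. Let $\varrho'$ and $\varrho''$ be the empirical measures of the first $n$ and of the remaining particles. By exchangeability, $\bE\,q(\varrho''-\varrho')\le C/n$. Since $\rho_Y=\bE[\varrho''|Y]$ is the best $Y$-measurable approximation of $\varrho''$, also $\bE\,q(\varrho''-\rho_Y)\le C/n$. Thus $\bE|q_N-q(\rho_Y)|\to0$, uniformly in $\Psi$. Since $H_N=\dG(h)-\frac N2q_N+O(1)$, averaging \eqref{eq:leading1} for $\gamma_Y$ gives \eqref{eq:leading}.

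\step3{Conclusion} Let $f,\widetilde f$ be smooth functions of $\cN_+/N$ with $f^2+\widetilde f^2=1$, such that $f=1$ below $2\delta$ and $f=0$ above $3\delta$. The operator $H_N-\dG(h_{u_0})$ has norm $O(N)$ and changes $\cN_+$ by at most $2$, while $\dG(h_{u_0})$ commutes with $\cN_+$. Therefore
$$H_N=fH_Nf+\widetilde fH_N\widetilde f+O(N^{-1}).$$
On the range of $f$, \eqref{eq:Bog} gives $\pm R_N\le C\sqrt\delta\,(\bH-E_{\rm B}+1)$. For small fixed $\delta$, the gap of $\bH$ then yields
$$f\big(H_N-E_N+|\Theta_N\ra\la\Theta_N|\big)f\ge cf^2 .$$
Next, $\|[q_N,\cN_+]\|\le C$, so Fourier inversion gives $\|[G(q_N),\widetilde f\,]\|\le C/N$. As $G(q_N)\chi=0$, it follows from \eqref{eq:leading} that
$$\chi\widetilde f(H_N-E_N)\widetilde f\chi\ge cN\chi\widetilde f^2\chi-C/N .$$
Adding these bounds and using $f\Theta_N=\Theta_N+o(1)$, we obtain
$$\chi\big(H_N-E_N+|\Theta_N\ra\la\Theta_N|\big)\chi\ge c\chi^2-o(1).$$
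By the IMS formula and $\chi\Theta_N=\Theta_N+o(1)$, the expectation of the left side in $\Psi$ is $\Re\la\chi^2\Psi,(H_N-E_N+|\Theta_N\ra\la\Theta_N|)\Psi\ra+o(1)$. This proves \eqref{eq:gap}.
\end{proof}

Outside the barrier we use commutators. For a smooth real function $a$, let
$$D_a=\dG(2\nabla a\cdot\nabla+\Delta a),\qquad \cK_a=[H_N,D_a].$$
In particular, $\cK_{\la x\ra^2}=4i[H_N,A]$.

\begin{lemma}[Virial estimates]\label{lem:virial}
As quadratic forms,
\begin{align}
i[H_N,A]&\ge\widetilde\chi\,\cT\,\widetilde\chi-CN\chi^2-C,\label{eq:virial}\\
\cK_{\la x\ra^{3/2}}&\ge\tfrac12\widetilde\chi^2\,\dG(\la x\ra^{-5/2})-CN\chi^2-C.\label{eq:Morawetz}
\end{align}
\end{lemma}

\begin{proof}
A direct computation gives
\begin{align}\label{eq:Ka}
\cK_a={}&\dG\big(-4\nabla\cdot(\operatorname{Hess}a)\nabla-\Delta^2a-2\nabla a\cdot\nabla V\big)\\
&-\frac2{N-1}\sum_{j<k}\big(\nabla a(x_j)-\nabla a(x_k)\big)\cdot\nabla w(x_j-x_k).\nonumber
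\end{align}
Let $a=\la x\ra^p$ with $p\in\{3/2,2\}$. For $p=3/2$ we have $\operatorname{Hess}a\ge\frac34\la x\ra^{-1/2}$ and $-\Delta^2a\ge\frac{15}{16}\la x\ra^{-5/2}$. In both cases $\cK_a\ge-CN$. By the IMS formula, it remains to consider functions $\Psi$ supported in $\{q_N\le3\kappa\}$.

The second line of \eqref{eq:Ka} is bounded in absolute value by
$$\sum_j\la x_j\ra^{p-2}W_j(x_j),\qquad W_j(x)=\frac CN\sum_{k\ne j}\la x-x_k\ra^{-4}.$$
Since $g*g\ge0$ and $(g*g)(0)>0$, the condition $q_N\le3\kappa$ implies that each unit ball contains at most $C\sqrt\kappa N$ particles. Fix $(x_k)_{k\ne j}$ such that $\Psi$ does not vanish identically in $x_j$. Then $\|W_j\|_{L^\infty}\le C\sqrt\kappa$ and $\|W_j\|_{L^1}\le C$, so $\|W_j\|_{L^{3/2}}\le C\kappa^{1/6}$. Sobolev's inequality in $x_j$ gives
$$\int\la x_j\ra^{p-2}W_j(x_j)|\Psi|^2\le C\kappa^{1/6}\int\big|\nabla_j\big(\la x_j\ra^{p/2-1}\Psi\big)\big|^2 .$$
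For small $\kappa$, this is a small fraction of the positive terms in \eqref{eq:Ka}. The same holds for the term with $V$, by \eqref{eq:V} and, for $p=2$, Hardy's inequality.
\end{proof}

\section{Evolution of Hartree states in imaginary time}\label{sec:quasi}

\begin{proof}[Proof of Proposition \ref{prop:quasi}]
\step1{Stochastic representation} Let $\sigma_n=g*f_n$, where $(f_n)$ is a real orthonormal basis of $L^2(\R^3)$. Then $\sum_n\sigma_n(x)\sigma_n(y)=-w(x-y)$. With independent Brownian motions $\mathsf B_n$, consider the It\^o equation
\begin{equation}\label{eq:SPDE}
\mathrm d\varphi_t=-h\varphi_t\dd t+\frac1{\sqrt{N-1}}\sum_n\sigma_n\varphi_t\dd\mathsf B_n(t).
\end{equation}
We write $\bE_u$ for the expectation with $\varphi_0=u$, and $\bE=\bE_{u_0}$. Since $\sum_n|\partial^\alpha\sigma_n(x)|^2=\|\partial^\alpha g\|^2$, this linear equation is well-posed in all Sobolev spaces with polynomial weights, with continuous paths and finite moments \cite{DPZ}. By the Feynman--Kac formula, $\varphi_t\ge0$ and $\varphi_t\ne0$. For $E\in\R$, let
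$$u_t=\varphi_t/\|\varphi_t\|,\qquad Z_t=e^{Et}\|\varphi_t\|^N,\qquad\theta=\inf\{t\ge0:u_t\in\cS\}.$$
For initial data in $\cD$, we have $u_t\in\cD$ for $t\le\theta$, and $u_\theta\in\partial\cS$ if $\theta<\infty$.

Let $f$ be a $C^2$ function on the unit sphere, extended homogeneously with degree zero. By It\^o's formula, the drift of $Z_tf(u_t)$ is $Z_t(\cL f)(u_t)$, where
\begin{align}\label{eq:L}
\cL f&=(\cL1)f-Df[\zeta_u]+\frac{1}{N-1}\Big(\frac12\sum_nD^2f[\sigma_nu,\sigma_nu]-Df[(w*u^2)u]\Big),\\
\cL1&=E-N\cE(u)+O(1).\nonumber
\end{align}
For $f=\cE$ we have $Df[v]=2\la\zeta_u,v\ra$, and the large bracket is $O(1+\cE(u))$. For $f(u)=u^{\otimes N}$, It\^o's formula applied to $\varphi_t^{\otimes N}$ gives the exact identity
\begin{equation}\label{eq:HS}
\cL(u^{\otimes N})=(E-H_N)u^{\otimes N}.
\end{equation}

\step2{A quasi-stationary measure} Let $I(T)=\int_0^T\bE[Z_t;\theta>t]\dd t$, and let $E_c$ be the supremum of those $E$ for which $I(\infty)<\infty$. We claim that
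\begin{equation}\label{eq:Ec}
|E_c-N\eH|\le C.
\end{equation}
The lower bound holds because $\cL1\le E-N\eH+C$ on $\cD$. For the upper bound, put $x=\cE(u)-\eH$ and $f=(L/N-x)_+^3\,\1(q(u^2)\ge\kappa)$. This function is $C^2$ and is supported near $u_0$. By convexity in $x$ and Lemma \ref{lem:coercive}(ii), on its support
$$\cL f\ge(E-N\eH-L-C)f+3(L/N-x)_+^2\,(cx-C/N).$$
For large fixed $L$, the last term is non-negative if $x\ge L/(2N)$, and it is at least $-Cf$ otherwise. So $\cL f\ge0$ for $E=N\eH+C'$. As $f\le f(u_0)$ and $f=0$ on $\cS$, we get $\bE[Z_t;\theta>t]\ge1$ for this $E$, which proves \eqref{eq:Ec}.

From now on, $E=E_c+e^{-N^2}$. Then $I(T)\to\infty$, while $I(T)\exp(-2e^{-N^2}T)$ stays bounded. Hence we can fix $T$ such that $I:=I(T)\ge e^{N^2}$ and $\bE[Z_T;\theta>T]\le3e^{-N^2}I$. Define positive measures on $\cD$ by
\begin{gather*}
\pi_0(f)=\frac1I\,\bE\int_0^{\theta\wedge T}Z_tf(u_t)\dd t,\\
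\nu_0(f)=\frac1I\,\bE[Z_\theta f(u_\theta);\theta\le T],\qquad \nu_1(f)=\frac1I\,\bE[Z_Tf(u_T);\theta>T].
\end{gather*}
Here $\pi_0$ is a probability measure, $\nu_0$ is carried by $\partial\cS$, and $\nu_1(1)\le3e^{-N^2}$. Dynkin's formula reads
\begin{equation}\label{eq:Dynkin}
\pi_0(\cL f)=\nu_0(f)+\nu_1(f)-f(u_0)/I .
\end{equation}

\step3{Concentration and moments} With $x=\cE(u)-\eH\ge0$, we have on $\cD$
$$\cL1\le C-Nx,\qquad \cL x\le(C-Nx)x-2\|\zeta_u\|^2+\frac{C(1+x)}N\le\frac CN-2\|\zeta_u\|^2 .$$
By \eqref{eq:Dynkin} and Lemma \ref{lem:coercive}(ii), this gives
\begin{equation}\label{eq:pi-conc}
\pi_0\big(\|u-u_0\|_{H^1}^2\big)\le C\pi_0(\cG)\le C/N .
\end{equation}

Next we use the negativity of $\mu$ to control $\|u\|_\Sigma$. For normalized $u$,
\begin{equation}\label{eq:Sigma}
\la u,h_uu\ra_\Sigma\ge\big(\mu/2-C\|u-u_0\|\big)\|u\|_\Sigma^2-C .
\end{equation}
Indeed, the part of the left side with derivatives is at least $c\|u\|_{H^{21}}^2-C\|u\|_{H^{20}}^2\ge-C$. In the weighted part, $\la\la x\ra^{40}u,-\Delta u\ra\ge-C\|\la x\ra^{19}u\|^2$, and the potential is bounded by $|V|+|w*u_0^2|+C\|u-u_0\|$. The coefficients which vanish at infinity contribute at most $\frac12|\mu|\,\|u\|_\Sigma^2+C$.

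Let $Y=e^{\alpha N\cE(u)}\|u\|_\Sigma^{\beta N}$ with small $\alpha,\beta>0$. We have $\sum_n\la\zeta_u,\sigma_nu\ra^2\le C\|\zeta_u\|^2$ and $\mu_u\le\mu+\cG+C\sqrt\cG$. Together with \eqref{eq:L} and \eqref{eq:Sigma}, this gives on $\cD$
\begin{align*}
\frac{\cL Y}{NY}\le{}&-(\cE(u)-\eH)-(2\alpha-C\alpha^2)\|\zeta_u\|^2+C\beta^2\\
&+\beta\Big(\frac\mu2+\cG+C\sqrt\cG+\frac C{\|u\|_\Sigma^2}\Big)+\frac{C(1+\cG)}N .
\end{align*}
For small $\alpha$, the first two terms are at most $-\alpha\cG$. If $\beta$ is then chosen small and $N$ is large, the right side is at most $\beta(\mu/4+C\|u\|_\Sigma^{-2})$. Hence $\cL Y\le-Y+e^{CN}$. Dynkin's formula, with localization and Fatou's lemma, yields
\begin{equation}\label{eq:moments}
(\pi_0+\nu_0+\nu_1)\big(\|u\|_\Sigma^{\beta N}\big)\le e^{CN}.
\end{equation}
We fix $M$ so large that
\begin{equation}\label{eq:tail}
(\pi_0+\nu_0+\nu_1)\big(\|u\|_\Sigma^3\,\1(u\notin B_M)\big)\le e^{-(S+2)N}.
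\end{equation}

\step4{The mass of the exit measure} We prove that
\begin{equation}\label{eq:exit}
\nu_0(1)=e^{-NS+o(N)}.
\end{equation}
Fix $\tau\ge3$. Suppose that the initial data of \eqref{eq:SPDE} converge to $u$ in $H^1$ as $N\to\infty$. Then the solutions satisfy a large deviation principle in $C([0,\tau];H^1)$ with speed $N$, and the rate of a path is the infimum of $\frac12\int\|\xi_t\|^2\dd t$ over the controls which produce it from $u$. This follows from the criterion of Budhiraja and Dupuis \cite{BD}, which has two hypotheses.
\begin{itemize}
\item The paths produced by a closed ball of controls form a compact set.
\item If adapted controls in such a ball converge in law for the weak topology, then the solutions of \eqref{eq:SPDE} with the added drift $(g*\xi_t)\varphi_t$ converge in law to the path produced by the limit.
\end{itemize}
Both follow from \eqref{eq:cont}. For the second, one also uses that, by Gr\"onwall's inequality, the noise changes the solution by $O(N^{-1/2})$ in $L^2(\mathbb P;C([0,\tau];H^1))$.

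For $u\in\cD$, let
$$\Lambda(u)=\bE_u[Z_\theta;\tau-1<\theta\le\tau],\qquad\Lambda'(u)=\bE_u[Z_\theta;\theta\le\tau].$$
Both are at most $e^{C\tau}$, since $\cL1\le C$ on $\cD$. By the Markov property,
\begin{align*}
I\pi_0(\Lambda)&=\int_0^T\bE[Z_\theta;t+\tau-1<\theta\le t+\tau]\dd t\ge\bE[Z_\theta;\tau<\theta\le T],\\
I\pi_0(\Lambda')&=\int_0^T\bE[Z_\theta;t<\theta\le t+\tau]\dd t\le\tau\,\bE[Z_\theta;\theta\le T+\tau].
\end{align*}
By the choice of $T$, this implies
\begin{equation}\label{eq:sandwich}
\tau^{-1}\pi_0(\Lambda')-3e^{C\tau-N^2}\le\nu_0(1)\le\pi_0(\Lambda)+e^{C\tau-N^2}.
\end{equation}

\emph{Upper bound.} Let $\Xi(\varphi)$ be the supremum of $\log\|\varphi_t\|+\eH t$ over those $t\in[\tau-1,\tau]$ for which $\varphi_s\in[0,\infty)\cD$ for all $s\le t$ and $\varphi_t\in[0,\infty)\cS$. This functional is upper semicontinuous, and $Z_\theta\le e^{N\Xi+C\tau}$ on the event in $\Lambda$. Moreover, $\bE_u[Z_\theta^2;\theta\le\tau]\le e^{CN\tau}$ by It\^o's formula, so large values of $Z_\theta$ can be cut off. Varadhan's upper bound and the compactness of $B_M$ give
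$$\limsup_{N\to\infty}\frac1N\log\sup_{B_M\cap\cD}\Lambda\le-\inf J .$$
The infimum is over controlled paths which start in $B_M$, stay in $\cD$, and are in $\cS$ at a final time in $[\tau-1,\tau]$. If such a path has $J\le S$, then Lemma \ref{lem:paths}(i) gives $t_0\le\tau-2$ with $\cG(u_{t_0})\le C_M/\tau$. So $J\ge S-C_M\tau^{-1/2}$ by Lemma \ref{lem:paths}(iii). Using \eqref{eq:tail} and \eqref{eq:sandwich}, and letting $\tau\to\infty$ after $N\to\infty$, we obtain the upper bound in \eqref{eq:exit}.

\emph{Lower bound.} Let $\delta>0$. Choose a controlled path $\varphi^*$ from $u_0$ which first reaches $\cS$ at time $t_1$, with action at most $S+\delta$. Continue it by the gradient flow until time $t_1+\delta'$, when its energy is below $\eH$, and take $\tau\ge t_1+\delta'$. Every solution of \eqref{eq:SPDE} in a sufficiently thin $H^1$-tube around this path has $|\theta-t_1|\le\delta'$. For small $\delta'$ it therefore satisfies
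$$N^{-1}\log Z_\theta\ge\log\|\varphi^*_{t_1}\|+\eH t_1-\delta .$$
The large deviation lower bound for the tube gives $\Lambda'(u)\ge e^{-N(S+4\delta)}$, uniformly for $\|u-u_0\|_{H^1}\le N^{-1/4}$. By \eqref{eq:pi-conc}, this set has $\pi_0$-measure $1-o(1)$. With \eqref{eq:sandwich}, this proves \eqref{eq:exit}.

\step5{Conclusion} Let $\psi_0=\pi_0(u^{\otimes N})$, so that $\|\psi_0\|\le1$. By \eqref{eq:HS} and \eqref{eq:Dynkin},
\begin{equation}\label{eq:r0}
(E-H_N)\psi_0=\nu_0(u^{\otimes N})+\nu_1(u^{\otimes N})-u_0^{\otimes N}/I .
\end{equation}
For $u\ge0$ put $v=\sqrt N\,Qu$. Uniformly for $\|v\|\le L$, the vector $U_Nu^{\otimes N}$ differs by $o(1)$ from the coherent state $e^{-\|v\|^2/2}e^{a^*(v)}\Omega$. Since $v$ and $k$ are real,
$$\la\Theta_N,u^{\otimes N}\ra=c_0\exp\big(\tfrac12\la v,kv\ra-\tfrac12\|v\|^2\big)+o(1)$$
has a positive main term. By \eqref{eq:pi-conc}, $\pi_0(\|v\|>L)\le C/L^2$. The region $\|v\|\le L_0$ contributes a fixed positive amount for suitable $L_0$, and letting $L\to\infty$ after $N\to\infty$ gives $\la\Theta_N,\psi_0\ra\ge c$.

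Set $\psi=\psi_0/\|\psi_0\|$, and let $\pi,\nu$ be the restrictions of $\pi_0,\nu_0$ to $B_M$, divided by $\|\psi_0\|$. The formula for $m$ and part (ii) follow from \eqref{eq:tail}, \eqref{eq:exit} and \eqref{eq:r0}. Part (iii) follows in the same way, because $\|(A/N)^ju^{\otimes N}\|\le C\|u\|_\Sigma^j$ for $j\le3$, and $\|Au^{\otimes N}\|=\sqrt N\|A_1u\|$ for real $u$.

Finally, $(E-E_N)\la\Theta_N,\psi\ra=\la\Theta_N,r\ra+\la(H_N-E_N)\Theta_N,\psi\ra\to0$, so $E-E_N\to0$. Consider $\Psi=\psi-\la\Theta_N,\psi\ra\Theta_N$. By \eqref{eq:gap}, $\|\chi\Psi\|\to0$. By \eqref{eq:pi-conc}, $\|\cN_+^{1/2}\Psi\|\le C$, so $\|\widetilde\chi\Psi\|\to0$ by \eqref{eq:conc}. This proves (i).
\end{proof}

\section{Evolution of Hartree states in real time}\label{sec:real}

\begin{proof}[Proof of Proposition \ref{prop:overlap}]
Let $u(s)$ solve the Hartree equation $i\partial_su(s)=h_{u(s)}u(s)$ with $u(0)=u$. By conservation of energy it cannot cross the barrier, so \eqref{eq:outer} holds for all $s$.

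\step1{Dispersion} Let $\|f\|_{(p)}$ be the $\ell^p$-norm of the $L^2$-norms of $f$ on the cubes of the unit lattice. Interpolating between $\|e^{is\Delta}f\|_{(\infty)}\le C\la s\ra^{-3/2}\|f\|_{(1)}$ and unitarity, we get
$$\|e^{is\Delta}f\|_{(8)}\le C\la s\ra^{-9/8}\|f\|_{(8/7)}.$$
Put $y(s)=\|u(s)\|_{(8)}$. By Sobolev's inequality, $y(s)\le C\sqrt{e_*}$. The inequalities of H\"older and Young give $\|Vu(s)\|_{(8/7)}\le C\varepsilon y(s)$ and
$$\|(w*|u(s)|^2)u(s)\|_{(8/7)}\le C\|u(s)\|_{(24/7)}^3\le Cy(s)^{5/3}\le Ce_*^{1/3}y(s).$$
By Duhamel's formula,
$$y(s)\le CM\la s\ra^{-9/8}+C(\varepsilon+e_*^{1/3})\int_0^s\la s-s'\ra^{-9/8}y(s')\dd s',$$
with $C$ depending only on $g$. For small $\varepsilon$ and $e_*$, we conclude that
\begin{equation}\label{eq:decay}
y(s)\le CM\la s\ra^{-9/8}.
\end{equation}

Let $d(s)=\min_\vartheta\|u(s)-e^{i\vartheta}v\|$. We claim that
\begin{equation}\label{eq:noreturn}
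d(s)^2\ge c\min\{1,d^2+s^2\}.
\end{equation}
For large $s$ this follows from \eqref{eq:decay}. For bounded $s$ we use the virial identity. By \eqref{eq:V} and \eqref{eq:outer},
$$\frac{\mathrm d}{\mathrm ds}\la u(s),A_1u(s)\ra\ge(2-4\varepsilon)\|\nabla u(s)\|^2-C\|\nabla u(s)\|^3\ge\|\nabla u(s)\|^2\ge\eH .$$
The expectation of $A_1$ vanishes in $u$ and in $e^{i\vartheta}v$, since $u$ and $v$ are real. As $\|A_1u(s)\|$ is bounded on bounded time intervals, we get $d(s)\ge cs$. Also $d(s)\ge d-Cs$, because $u,v\ge0$ implies $d(0)=d$. These two bounds give \eqref{eq:noreturn}.

\step2{Exponential concentration} Let $P=|u(s)\ra\la u(s)|$, $P^\perp=1-P$ and $\cN_s=\dG(P^\perp)$. We follow the argument given for finite times in \cite{GRD}, and keep track of the decay. For a function $0<\beta(s)\le1$, let $\Phi=e^{\beta(s)\cN_s}e^{-isH_N}u^{\otimes N}$. With $W=w*|u(s)|^2$ and $w_{jk}=w(x_j-x_k)$,
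$$H_N-\dG(h_{u(s)})=\frac1{N-1}\sum_{j<k}\big(w_{jk}-W(x_j)-W(x_k)\big).$$
Since $P_kw_{jk}P_k=W(x_j)P_k$, the parts of this operator which raise $\cN_s$ are
\begin{align*}
\cZ_1&=\frac1{N-1}\sum_{j\ne k}P_j^\perp P_k^\perp\big(w_{jk}-W(x_j)\big)P_jP_k^\perp,\\
\cZ_2&=\frac1{N-1}\sum_{j<k}P_j^\perp P_k^\perp w_{jk}P_jP_k .
\end{align*}
We have $\|w_{12}P_1\|+\|W\|_{L^\infty}+\|w_{12}u(s)^{\otimes2}\|\le Cy(s)$. Hence
$$|\la\Phi,\cZ_1\Phi\ra|\le Cy(s)N\|P_1^\perp\Phi\|\,\|P_2^\perp\Phi\|=Cy(s)\la\Phi,\cN_s\Phi\ra .$$
The usual Hilbert--Schmidt bound for pair creation operators gives $|\la\Phi,\cZ_2\Phi\ra|\le Cy(s)\la\Phi,(\cN_s+1)\Phi\ra$. Therefore
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\|\Phi\|^2&\le2\beta'\la\Phi,\cN_s\Phi\ra+4\sum_{j=1}^2\sinh(j\beta)\,|\la\Phi,\cZ_j\Phi\ra|\\
&\le(2\beta'+C_1\beta y)\la\Phi,\cN_s\Phi\ra+C_1y\|\Phi\|^2 .
\end{align*}
Choose $\beta(s)=\exp(-C_1\int_0^sy)$. By \eqref{eq:decay}, $\beta(s)\ge c$ and $\|\Phi\|\le C$ for all $s\ge0$. Consequently,
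$$|F_{v,u}(s)|\le C\|e^{-c\,\cN_s}v^{\otimes N}\|=C\big(1-(1-e^{-2c})\|P^\perp v\|^2\big)^{N/2}.$$
Since $\|P^\perp v\|^2\ge d(s)^2/2$, part (i) follows from \eqref{eq:noreturn}.

\step3{Short times} Let $d$ and $|s|$ be small, so that $\omega(s)=\la v,e^{-ish}u\ra$ has modulus at least $1/2$. Multiply the interaction in $H_N$ by a complex parameter $z$, call the result $H_N(z)$, and consider
$$\cZ(z)=\omega(s)^{-N}\la v^{\otimes N},e^{-isH_N(z)}u^{\otimes N}\ra .$$
We expand $\cZ$ in the Dyson series in the bounded operator $w$. Each term defines a graph on $\{1,\dots,N\}$. Operators acting on different particles commute, so after summing over the relative time orderings, the contributions factorize over the connected components. Thus
$$\cZ(z)=\sum_{\{X_1,\dots,X_l\}}\prod_i\phi(X_i),$$
where the sum is over families of disjoint sets with at least two elements. Put $x=|zs|\,\|w\|_{L^\infty}/(N-1)$. Every connected graph contains a spanning tree, so for $|X|=p$,
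$$|\phi(X)|\le2^p\,p^{p-2}x^{p-1}e^{xp^2/2}.$$
There are $\binom{N-1}{p-1}$ such sets containing a given $j$. Hence $\sum_{X\ni j}|\phi(X)|e^{|X|}\le1$ for every $j$, provided that $|zs|\le c$. Under this condition, the theorem of Koteck\'y and Preiss \cite{KP} shows that $\cZ$ has an analytic logarithm with $|\log\cZ|\le N$.

By Cauchy's estimate, the terms of order $z^3$ and higher contribute $O(N|s|^3)$ to $\log\cZ(1)$. The terms of order $z$ and $z^2$ are time integrals of connected expectations of at most three particles, with coefficients $O(N)$. They have three derivatives in $s$ of size $O(N)$, since $u,v\in B_M$ and the potentials are smooth. The same is true for $N\log\omega(s)$. Therefore
$$\log F_{v,u}(s)=N\big(b_0+b_1s+b_2s^2+O(|s|^3)\big),\qquad|b_j|\le C.$$
Since $u$, $v$ and $H_N$ are real, $F_{v,u}(-s)=\overline{F_{v,u}(s)}$, so $b_2$ is real. Moreover, $b_0=\log(1-d^2/2)$ and $b_1=-i(\cE(v,u)-\eH)$, where
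$$\cE(v,u)=\frac{\la v,hu\ra}{\la v,u\ra}-\frac{q(uv)}{2\la v,u\ra^2}.$$
This function is smooth and symmetric, and $\cE(u,u)=\cE(v,v)=\eH$. So the first-order terms in $u-v$ cancel, and interpolation between $L^2$ and $H^{20}$ gives
$$|b_1|\le C\|u-v\|_{H^1}^2\le Cd^{19/10}.$$
For $d,|s|\le N^{-2/5}$, both $N|b_1s|$ and $N|s|^3$ tend to zero. This proves (ii).
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We use the following case of the theorem of Jensen, Mourre and Perry \cite{JMP}. Let $H',A'$ be self-adjoint. Assume that $e^{isA'}$ is bounded on $D(H')$, uniformly for $|s|\le1$, and that the first three iterated commutators of $H'$ with $A'$ are $H'$-bounded. If $\1_{\mathcal I}(H')\,i[H',A']\,\1_{\mathcal I}(H')\ge c\,\1_{\mathcal I}(H')$ for an open interval $\mathcal I$, then
\begin{equation}\label{eq:JMP}
\big\|\la A'\ra^{-2}(H'-z)^{-j}\la A'\ra^{-2}\big\|\le C,\qquad j=1,2,
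\end{equation}
for $\Im z>0$ and $\Re z$ in any fixed compact subset of $\mathcal I$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E,\psi,r,\nu,m$ be as in Proposition \ref{prop:quasi}, and set
$$\widetilde H=H_N+|\psi\ra\la\psi|,\qquad R(z)=(H_N-z)^{-1},\qquad\widetilde R(z)=(\widetilde H-z)^{-1}.$$

\step1{Resolvent bounds} Let $\Psi$ be a unit vector in the range of $\1(|\widetilde H-E|<2\delta)$. By \eqref{eq:gap} and Proposition \ref{prop:quasi}(i), $\|\chi\Psi\|^2\le C\delta+o(1)$. Since $\cT\ge H_N$, the IMS formula gives
$$\la\widetilde\chi\Psi,\cT\widetilde\chi\Psi\ra\ge\Re\la\widetilde\chi^2\Psi,H_N\Psi\ra\ge N\eH\|\widetilde\chi\Psi\|^2-C .$$
The commutator of $|\psi\ra\la\psi|$ with $A$ has norm $O(\sqrt N)$. By \eqref{eq:virial}, for small fixed $\delta<1/2$,
$$\la\Psi,i[\widetilde H,A/N]\Psi\ra\ge\eH/2 .$$
The $j$-th commutator of $H_N$ with $A/N$ is, up to a phase, $N^{-j}(2^j\cT+O(N))$, and $\cT=\widetilde H-E+O(N)$. Together with Proposition \ref{prop:quasi}(iii), this shows that the hypotheses of \eqref{eq:JMP} hold for $\widetilde H-E$ and $A/N$ with constants independent of $N$. We apply \eqref{eq:JMP} to their direct sums over all large $N$. This gives
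\begin{equation}\label{eq:LAP}
|\la r,\widetilde R(z)r\ra|+|\partial_z\la r,\widetilde R(z)r\ra|\le Cm^2\qquad\text{for }|\Re z-E|\le\delta,\ \Im z>0 .
\end{equation}
In particular, $\la r,\widetilde R(z)r\ra$ has Lipschitz boundary values on $[E-\delta,E+\delta]$.

\step2{The resonance} Let $\ell(z)=E+1-z$ and $a(z)=\la\psi,r\ra+\la r,\widetilde R(z)r\ra$. The identity $(\widetilde H-z)\psi=\ell\psi-r$ gives $\widetilde R\psi=(\psi+\widetilde Rr)/\ell$, and hence
$$\la\psi,\widetilde Rr\ra=a/\ell,\qquad\la\psi,\widetilde R\psi\ra=(1+a/\ell)/\ell .$$
By the formula for rank-one perturbations,
\begin{equation}\label{eq:Feshbach}
\frac1{\la\psi,R(z)\psi\ra}=\frac1{\la\psi,\widetilde R(z)\psi\ra}-1=E-z-f(z),\qquad f=\frac a{1+a/\ell}.
\end{equation}
By \eqref{eq:LAP}, $|f|\le Cm$ and $|f'|\le Cm^2$. Let $E_N^*=E+O(m)$ be the unique solution of $E-x=\Re f(x)$ in $[E-\delta,E+\delta]$. Since $\la\psi,r\ra$ is real,
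\begin{equation}\label{eq:Gamma}
\Gamma_N:=2\Im f(E_N^*)=(2+o(1))\Im\la r,\widetilde R(E_N^*+i0)r\ra\le Cm^2 .
\end{equation}

\step3{Lower bound on the rate} We show that
\begin{equation}\label{eq:Gamma-lower}
\Gamma_N\ge c\,m^2N^{-1/2}\exp(-N^{1/6}).
\end{equation}
Together with \eqref{eq:Gamma} and $m=e^{-NS+o(N)}$, this proves \eqref{eq:main-rate}.

Let $\eta=e^{-\sqrt N}$ and $z=E+i\eta$. By \eqref{eq:LAP}, replacing $E_N^*+i0$ by $z$ in \eqref{eq:Gamma} costs $O(m^2\eta)$. Next we replace $\widetilde R$ by $R$. We have $\la\psi,r\ra=\la\psi,e^{-i(H_N-E)}r\ra+O(m^2)$. Propositions \ref{prop:quasi}(ii) and \ref{prop:overlap}(i), with $s=1$, then give $|\la\psi,r\ra|\le Cme^{-cN}$. Hence
$$|\la r,(R(z)-\widetilde R(z))r\ra|=|\la r,R(z)\psi\ra|\,|a(z)/\ell(z)|\le C\eta^{-1}m^2e^{-cN}.$$
Writing $R(z)$ as a time integral and using Proposition \ref{prop:quasi}(ii) again, we arrive at
\begin{multline}\label{eq:golden}
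\Im\la r,\widetilde R(E_N^*+i0)r\ra\\
=\iint\!\int_0^\infty e^{-\eta s}\Re\big(e^{is(E-N\eH)}F_{v,u}(s)\big)\dd s\dd\nu(u)\dd\nu(v)+O(m^2\eta).
\end{multline}
By Proposition \ref{prop:overlap}(i), the region where $\max\{d,s\}>N^{-2/5}$ contributes at most $Cm^2(e^{-cN^{1/5}}+\eta^{-1}e^{-cN})$ in absolute value. In the remaining region the integrand is \emph{positive}, by Proposition \ref{prop:overlap}(ii) and $|E-N\eH|\le C$. For $d,s\le N^{-1/2}$ it is at least $c$.

It remains to estimate the $\nu\otimes\nu$-measure of $\{d\le N^{-1/2}\}$. The norm $\|\cdot\|_\Sigma$ is equivalent to $\|(-\Delta+|x|^2)^{10}\cdot\|$. So $B_M$ lies within distance $N^{-1/2}/4$ of the span of the Hermite functions with eigenvalue at most $CN^{1/20}$, which has dimension $O(N^{3/20})$. Hence $B_M$ can be partitioned into at most $\exp(CN^{3/20}\log N)\le\exp(N^{1/6})$ sets of diameter at most $N^{-1/2}$. By the Cauchy--Schwarz inequality,
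$$(\nu\otimes\nu)\big(d\le N^{-1/2}\big)\ge m^2\exp(-N^{1/6}).$$
Since $1/6<1/5$, the positive part of \eqref{eq:golden} dominates all the errors. This proves \eqref{eq:Gamma-lower}.

\step4{The exponential law} For real $x$ with $|x-E|\le\delta$, \eqref{eq:Feshbach} gives
$$\la\psi,R(x+i0)\psi\ra=\frac{1+O(m^2)}{E_N^*-x-i\Gamma_N/2}.$$
So on this interval, the spectral measure of $\psi$ has a density which differs in $L^1$ by at most $Cm^2|\log\Gamma_N|\le CNm^2$ from the Cauchy density with center $E_N^*$ and half-width $\Gamma_N/2$. Both are probability measures, so their total variation distance on $\R$ is also at most $CNm^2$. Therefore
\begin{equation}\label{eq:survival}
\alpha(t):=\la\psi,e^{-itH_N}\psi\ra=e^{-itE_N^*-t\Gamma_N/2}+O(Nm^2)\qquad\text{for all }t\ge0.
\end{equation}
The vector $\Psi^\perp=e^{-itH_N}\psi-\alpha(t)\psi$ is orthogonal to $\psi$, and $\|(H_N-E)\Psi^\perp\|\le2\|r\|$. By \eqref{eq:gap}, $\|\chi\Psi^\perp\|\to0$ uniformly in $t$. By unitarity,
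\begin{equation}\label{eq:split}
\sup_{t\ge0}\|\Psi_N(t)-\alpha(t)\Theta_N-\Psi^\perp\|\to0 .
\end{equation}
Since $\chi\Theta_N=\Theta_N+o(1)$, this proves \eqref{eq:main-norm}.

\step5{The decayed part} Let $a=\la x\ra^{3/2}$, and let $a_R$ be $a$ multiplied by a smooth cut-off at scale $R$. By \eqref{eq:Ka}, $\pm(\cK_a-\cK_{a_R})\le CR^{-1/2}(\cT+N)$. Moreover, $\la\Psi^\perp,\cT\Psi^\perp\ra\le CN$ and
$$|\la\Psi^\perp,\cK_{a_R}\Psi^\perp\ra|\le2\|(H_N-E)\Psi^\perp\|\,\|D_{a_R}\Psi^\perp\|\le C_RNm .$$
We insert this in \eqref{eq:Morawetz}, and let first $N\to\infty$ and then $R\to\infty$. This gives
$$\sup_{t\ge0}N^{-1}\Tr\big(\la x\ra^{-5/2}\gamma_{\Psi^\perp}\big)\to0 .$$
If $b$ is compact, then $\|b\,\1(|x|>R)\|\to0$ as $R\to\infty$. Hence $N^{-1}\Tr(b\gamma_{\Psi^\perp})\to0$ uniformly in $t$. We may assume that $b$ is self-adjoint. The operator $N^{-1}\dG(b)$ is uniformly bounded, and $N^{-1}\dG(b)\Theta_N=\la u_0,bu_0\ra\Theta_N+o(1)$ because $\la\Theta_N,\cN_+\Theta_N\ra\le C$. Since $\la\Theta_N,\Psi^\perp\ra\to0$, \eqref{eq:main-dm} follows from \eqref{eq:survival} and \eqref{eq:split}.
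\end{proof}

\end{document}
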